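\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathcal{T}}}
\def\w{{\mathrm{w}}}
\def\supp{\mathop{\mathrm{supp}}\nolimits}
\def\dist{\mathop{\mathrm{dist}}\nolimits}
\def\wf{\mathop{\mathrm{WF}}\nolimits}
\def\op{\mathop{\mathrm{Op}}\nolimits}
\def\re{\mathop{\mathrm{Re}}\nolimits}
\def\im{\mathop{\mathrm{Im}}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Spectral gaps and singularities of Schr\"odinger solutions
under a Lagrangian nontrapping condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on scattering manifolds with trapped
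geodesics. In place of the nontrapping condition we require that every small
Lagrangian disc in phase space contain one point which escapes, stably under
small kicks. We then prove a resonance free strip and the optimal logarithmic
resolvent bound, and we show that singularities on trapped trajectories must
arrive from infinity. The dimension is arbitrary, and no hyperbolicity,
regularity or pressure condition is imposed on the trapped set. The criterion
covers fractal trapping on negatively curved surfaces and normally hyperbolic
trapping, as well as partially hyperbolic fractal sets with arbitrary central
dynamics. The proof is a positive commutator argument at the scale $h^{1/2}$.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be an $n$-dimensional scattering manifold of short-range type in
the sense of Ito and Nakamura \cite[Definition 1.1]{IN}. Outside a compact set
$M$ is $(1,\infty)\times\partial M$, with coordinates $(r,\theta)$, and $g$ is
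a short-range perturbation of a conic metric. We put $r=1$ on the rest of $M$.
Let $V\in C^\infty(M;\R)$ satisfy
$|\partial_r^k\partial_\theta^\alpha V|\le C_{k\alpha}r^{1-\mu-k}$ for some
$\mu>0$. We are interested in the solutions
\begin{align*}
u(t)=e^{-itH}u_0,\qquad H=-\triangle_g+V,\qquad u_0\in L^2(M),
\end{align*}
and in the resolvent of $-\triangle_g$ at high energy.

Put $p(x,\xi)=|\xi|_g^2$, $\Phi_t=\exp tH_p$ and $\Phi=\Phi_1$. Let
$\T_\pm\subset T^*M\setminus0$ be the set of points whose trajectories remain
bounded as $t\to\pm\infty$. The \textit{trapped set} is $K=\T_+\cap\T_-$, and
we write $K_1=K\cap\{p=1\}$. Near infinity $r^2$ is strictly convex along
geodesics \cite[proof of Lemma 2.1]{IN}. Thus there is $R_0$ such that, on
$T^*M\setminus0$,
\begin{align}
r\ge R_0,\ \pm H_pr\ge0\quad\Longrightarrow\quad
r\circ\Phi_{\pm t}\mbox{ increases to }\infty\mbox{ for }t\ge0.
\label{convex}
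\end{align}
Consequently $\T_\pm$ is closed in $T^*M\setminus0$, $K\subset\{r<R_0\}$, and
trajectories in $\T_\pm$ approach $K$ as $t\to\pm\infty$.

We fix $R>R_0$ and set $Q=\{r\le R,\ 1/2\le p\le2\}$. We give $T^*M$ the Sasaki
metric, which is compatible with the symplectic form, and denote the distance
by $d$. For $\nu>0$ the forward and backward \textit{escape costs} of
$q\in T^*M$ are
\begin{align}
D_\pm(q)=\inf_{q_0,q_1,\ldots\in Q}\Bigl\{d(q,q_0)
+\sum_{k=1}^\infty e^{-\nu k}d(\Phi^{\pm1}q_{k-1},q_k)\Bigr\}.
\label{cost}
\end{align}
This is the least total size of the kicks needed to keep the trajectory of $q$
in $Q$ forever, when later kicks are discounted at the rate $\nu$. The
\textit{Lagrangian discs} with center $q$ and radius $\ell$ are the sets
$\{\exp_qv;\ v\in L,\ |v|\le\ell\}$, where $L\subset T_q(T^*M)$ is a Lagrangian
subspace.

\begin{definition}\label{def}
We call $g$ Lagrangian nontrapping if there are $\nu,\delta>0$ such that
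\begin{align*}
\max_\Delta\,(D_++D_-)\ge\delta\ell
\end{align*}
for every Lagrangian disc $\Delta$ with center in $Q$ and radius
$\ell\le\delta$.
\end{definition}

The usual nontrapping condition says that $D_++D_->0$ at every point.
Definition~\ref{def} asks for only one escaping point in each Lagrangian disc.

Our main result is the following. As usual, we first replace the ends by an
absorbing potential $W\in C^\infty(M;[0,1])$, which vanishes on $\{r\le R\}$
and equals $1$ outside a compact set.

\begin{theorem}\label{main}
Suppose $g$ is Lagrangian nontrapping. Then there are $\gamma,C,h_0>0$ such
that
\begin{align*}
\lVert(-h^2\triangle_g-iW-z)^{-1}\rVert_{L^2\to L^2}
\le Ch^{-1-C|\im z|/h}\log(1/h)
\end{align*}
for $0<h\le h_0$, $|\re z-1|\le1/4$ and $-\gamma h\le\im z\le0$.
\end{theorem}

By the gluing theorem of Datchev and Vasy
\cite[Theorem 2.1, Sections 4.1 and 5]{DV}, on a manifold with Euclidean ends
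the continued cutoff resolvent obeys any polynomial bound of this form that
holds for the absorbing model. Hence there is a spectral gap.

\begin{corollary}\label{gap}
Suppose in addition that $g$ is Euclidean outside a compact set. There is
$\gamma'>0$ such that for $\chi\in C_0^\infty(M)$ the continuation of
$\chi(-\triangle_g-k^2)^{-1}\chi$ has no poles in
$\{\re k\ge C,\ -\gamma'\le\im k\le0\}$, and its norm there is at most
$C|k|^{-1+C|\im k|}\log|k|$.
\end{corollary}

We turn to singularities. For $q\notin\T_-$ let
$S_{-\infty}(q)=(r_-,\theta_-,\rho^-,\omega^-)$ be the classical scattering
data. Ito and Nakamura \cite[Theorem 1.2]{IN} proved that, for such $q$ and
$t_0>0$,
\begin{align}
q\in\wf(u(t_0))\iff S_{-\infty}(q)\in\wf(e^{-it_0H_0}J^*u_0).\label{IN}
\end{align}
Here $H_0=-\partial_r^2$ on $\R\times\partial M$, and $J$ is their
identification operator. The points of $\T_-$ are left out of (\ref{IN}). A
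singularity can reach them after a delay which tends to zero with the
wavelength, so we use a wave front set that is uniform in time. We write
$q\notin\wf_{t_0}(u)$ if, for some $a\in C_0^\infty(T^*M)$ with $a(q)\ne0$,
\begin{align*}
\lVert a^\w(x,hD_x)u(t)\rVert=O(h^\infty)\quad
\mbox{uniformly for $t$ near $t_0$}.
\end{align*}
Clearly $\wf(u(t_0))\subset\wf_{t_0}(u)$. We denote by
$\wf^{\mathrm{rh}}$ the radially homogeneous wave front set
\cite[Definition 3.1]{IN}, which is defined by testing with the operators
$a^\w(hr,\theta,hD_r,hD_\theta)$.

\begin{theorem}\label{sing}
Suppose $g$ is Lagrangian nontrapping, and let $u_0\in L^2(M)$, $t_0>0$. Then
\begin{align}
\wf_{t_0}(u)\cap\T_-\ne\varnothing\iff
\wf_{t_0}(u)\cap(\T_+\setminus\T_-)\ne\varnothing.\label{iff}
\end{align}
If $(-2t_0\rho^-,\theta_-,\rho^-,\omega^-)\notin\wf^{\mathrm{rh}}(u_0)$ for the
scattering data of every point of $\T_+\setminus\T_-$, then the whole wave
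front set is given by
\begin{align*}
\wf(e^{-it_0H}u_0)=S_{-\infty}^{-1}\bigl(\wf(e^{-it_0H_0}J^*u_0)\bigr).
\end{align*}
In particular $u(t_0)$ is smooth if $r^Nu_0\in L^2(M)$ for all $N$.
\end{theorem}

The hypothesis can be checked in the following situations.

\begin{theorem}\label{classes}
Each of the conditions {\rm(A)}, {\rm(B)} implies that $g$ is Lagrangian
nontrapping.
\begin{itemize}
\item[\rm(A)] Over $K_1$ there is a continuous invariant splitting
$T(T^*M)=E^s\oplus E^c\oplus E^u$ with $\dim E^s=\dim E^u=1$ such that, for
some $C,\kappa>0$, all $t\ge0$ and all unit vectors $v^s,v^c,v^u$ in the three
subspaces at the same point,
\begin{align*}
|d\Phi_tv^s|\le Ce^{-\kappa t}|d\Phi_tv^c|,\qquad
|d\Phi_tv^c|\le Ce^{-\kappa t}|d\Phi_tv^u|.
\end{align*}
Moreover, $K_1$ contains no nonconstant Lipschitz curve which is tangent to
$E^u$ almost everywhere, and likewise for $E^s$.
\item[\rm(B)] $K_1$ is a hyperbolic set, and there is $\delta>0$ such that
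every Lagrangian disc with center in $Q$ and radius $\ell\le\delta$ contains a
point at distance at least $\delta\ell$ from $K$.
\end{itemize}
\end{theorem}

\noindent
{\bf Remarks 1.}\
In (A) nothing is assumed about the dynamics along $E^c$. For example, let
$\Sigma$ be a nonelementary convex cocompact hyperbolic surface of infinite
area, and consider $dy^2+f(y)^2g_\Sigma$ on $\R\times\Sigma$. Suppose that
$yf'(y)>0$ for $|y|\ge1$ and that $f$ is $C^2$-close to $1$ on $[-1,1]$, and
attach a conic end to a strictly convex neighborhood of the trapped geodesics.
The splitting persists from the product metric, and $K$ projects into the
transversally Cantor trapped set of $\Sigma$, so (A) holds. If $f$ has a
nondegenerate local maximum, then $K_1$ is not a manifold, it contains closed
orbits with elliptic Floquet multipliers, and its Hausdorff dimension can be
arbitrarily close to $\dim S^*M=5$. If $\Sigma$ is taken compact instead,
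separation of variables gives $O(h^\infty)$ quasimodes. So the hypothesis on
curves in (A) cannot be dropped.

\noindent
{\bf 2.}\
In (B) there is no restriction on the ratios of the expansion rates. The
condition on discs holds, for instance, if the Assouad dimension of $K_1$ is
less than $n$. Indeed, a rescaled limit of $K$ is invariant along the
symplectic plane spanned by $H_p$ and $\xi\cdot\partial_\xi$. If it contains a
Lagrangian disc, it therefore contains a disc of dimension $n+1$.

\noindent
{\bf 3.}\
The dynamical hypotheses of several known gap theorems are special cases.
Condition (A) holds for the trapped sets of the surfaces in \cite{BD,Tao} and
of the complex hyperbolic quotients in \cite{Cu}. The proof for (B) also
applies to the normally hyperbolic trapped sets of \cite{WZ,NZ2}; see the end
of Section~2.

\noindent
{\bf 4.}\
The logarithm in Theorem~\ref{main} cannot be removed if $K\ne\varnothing$;
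see \cite{BBR}. The width $\gamma$ comes from a compactness argument and is not
explicit. Our condition is sufficient, and we do not claim that it is necessary
or that it holds for every hyperbolic trapped set. In particular we do not
settle Zworski's conjecture \cite[Conjecture 3]{Zw2} that hyperbolicity alone
gives a gap, and we do not recover the pressure theorem of \cite{NZ1}.

\medskip
Microlocal smoothing along nontrapped geodesics goes back to Craig, Kappeler
and Strauss \cite{CKS} and Wunsch \cite{Wu}. The wave front set in the
nontrapped region was characterized by Hassell and Wunsch \cite{HW} and by Ito
and Nakamura \cite{IN}; see Fujii and Ito \cite{FI} for a recent spacetime
version. Doi \cite{Doi} showed that any trapping destroys the local gain of
half a derivative. Taira \cite{Ta} showed that the fundamental solution is
nevertheless smooth if the resolvent is polynomially bounded in a suitable
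strip, and that it can be singular when there is a stable closed geodesic. The
problem is thus to decide which trapped sets admit such a bound.

Ikawa \cite{Ik} and Nonnenmacher and Zworski \cite{NZ1} treated hyperbolic
trapped sets under a pressure condition, and Datchev \cite{Da} transferred the
estimate of \cite{NZ1} to scattering manifolds. Normally hyperbolic symplectic
submanifolds were treated in \cite{WZ,NZ2}. The pressure condition was removed
for hyperbolic surfaces by Bourgain and Dyatlov \cite{BD}, through the fractal
uncertainty principle of Dyatlov and Zahl \cite{DZa}. Building on \cite{DJN},
Vacossin \cite{Va} and Tao \cite{Tao} extended this to other two-dimensional
hyperbolic systems. In higher dimensions there are results for real and complex
hyperbolic quotients whose limit sets contain no circles, respectively no
complex circles \cite{Co,Tao,Cu}. The use of the fastest direction, as in (A),
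is due to Dyatlov and J\'ez\'equel \cite{DJ} and Athreya, Dyatlov and Miller
\cite{ADM}.

The works based on the fractal uncertainty principle propagate for times of
order $\log(1/h)$ and use the regularity of the invariant foliations. We use
neither. Our commutant is built from
\begin{align*}
\log(1+h^{-1/2}D_+)-\log(1+h^{-1/2}D_-).
\end{align*}
This is modelled on the escape functions of Sj\"ostrand and Zworski \cite{SZ},
with the distances to $\T_\pm$ replaced by costs of pseudo-orbits, a device
known in topological dynamics \cite{FP}. In \cite{SZ} the function is
regularized at a scale much larger than $h^{1/2}$, so that the sharp
G\r{a}rding inequality applies. We regularize slightly below $h^{1/2}$, where
it does not. What replaces it is the observation that, for any geodesic flow,
each blow-up limit of $D_\pm$ is constant along a Lagrangian subspace. The
commutator is then, in the limit, a sum of two multiplication operators in two
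Schr\"odinger representations, and an uncertainty principle makes this sum
strictly positive.

Section~2 contains the classical mechanics, including the proof of
Theorem~\ref{classes}. The uncertainty principle is proved in Section~3 and the
commutator estimate in Section~4. Theorems~\ref{main} and \ref{sing} are
deduced in Section~5.

\section{Classical trajectories and escape costs}

The two lemmas below use no assumption on the trapped set. We state them for
$D_+$. They hold for $D_-$ with $\Phi$ replaced by $\Phi^{-1}$.

\begin{lemma}\label{basic}
The function $D_+$ is $1$-Lipschitz, and
\begin{align}
e^\nu D_+\le D_+\circ\Phi\le CD_+\quad\mbox{on }Q.\label{mono}
\end{align}
Moreover, $D_+(q)=0$ if and only if $\Phi^kq\in Q$ for all $k\ge0$.
\end{lemma}
\textit{Proof.}
Separating the first term in (\ref{cost}), we have
\begin{align}
D_+(q)=\min_{q_0\in Q}\{d(q,q_0)+e^{-\nu}D_+(\Phi q_0)\}.\label{dp}
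\end{align}
The Lipschitz bound is clear, and the choice $q_0=q$ gives the first inequality
of (\ref{mono}). If $q_0$ is a minimizer, then
$D_+(\Phi q)\le D_+(\Phi q_0)+Cd(q,q_0)\le C'D_+(q)$. The last assertion
follows from (\ref{mono}) and $D_+\ge d(\cdot,Q)$.
\hfill$\square$

\smallskip
For $q_j\to q_*$ and $\ell_j\downarrow0$, we form $q_j+\ell_jY$ in canonical
coordinates near $q_*$ and regard $Y$ as a vector in $T_{q_*}(T^*M)$. The
limits below do not depend on the coordinates.

\begin{lemma}\label{blow}
Let $q_j\to q_*\in Q^\circ$, $\ell_j\downarrow0$ and $D_+(q_j)=O(\ell_j)$.
Along a subsequence the locally uniform limits
\begin{align*}
f_k(Y)=\lim_{j\to\infty}\ell_j^{-1}D_+(\Phi^kq_j+\ell_jY),\qquad k=0,1,\dots,
\end{align*}
exist and are $1$-Lipschitz. There is a Lagrangian subspace
$L\subset T_{q_*}(T^*M)$ along which both $f_0$ and $f_1\circ d\Phi(q_*)$ are
constant.
\end{lemma}
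\textit{Proof.}
We have $D_+(q_*)=0$, so $q_*\in\T_+$, and (\ref{convex}) shows that
$\Phi^kq_*\in Q^\circ$ for all $k\ge0$. By (\ref{mono}),
$D_+(\Phi^kq_j)=O(\ell_j)$ for each $k$, and the Arzel\`a--Ascoli theorem gives
the limits. Apply (\ref{dp}) at $\Phi^kq_j+\ell_jY$. The minimizer is within
$O(\ell_j)$ of this point, and for large $j$ all points at such a distance
belong to $Q$. Hence
\begin{align*}
f_k(Y)=\min_{Y'}\{|Y-Y'|+e^{-\nu}f_{k+1}(d\Phi\,Y')\}.
\end{align*}
Put $\omega_k(v)=\sup_Y|f_k(Y+v)-f_k(Y)|$. This is a continuous function with
$\omega_k(v)\le|v|$. Translating $Y$ and $Y'$ by $v$, we find
$\omega_k(v)\le e^{-\nu}\omega_{k+1}(d\Phi\,v)$. Therefore
\begin{align}
\omega_0(v)\le e^{-\nu}\omega_1(d\Phi\,v)\le e^{-\nu k}|d\Phi^k(q_*)v|,
\qquad k\ge1.\label{osc}
\end{align}
The map $d\Phi^k(q_*)$ is symplectic. By its polar decomposition there is a
Lagrangian subspace $L_k$ on which it has norm at most $1$. Let $L$ be a limit
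point of $L_k$. Each $v\in L$ is a limit of vectors $v_k\in L_k$ along a
subsequence, and (\ref{osc}) gives $\omega_0(v)=\omega_1(d\Phi\,v)=0$.
\hfill$\square$

\medskip
\noindent
\textit{Proof of Theorem \ref{classes} under} (A).
By homogeneity the splitting extends over $K_Q=K\cap Q$. Since $d\Phi_t$
preserves volume, it expands $E^u$ exponentially. Since it is symplectic, it
has the same norm as its inverse, and so $|d\Phi_tv^s||d\Phi_tv^u|$ is bounded
above and below. Thus $|d\Phi_tv^s||d\Phi_tv^c|\to0$, and $E^s$ is
symplectically orthogonal to $E^c$. A Lagrangian subspace contained in $E^c$
would then contain $E^s$, which is impossible. By compactness there is $c>0$
such that every Lagrangian subspace over $K_Q$ contains a unit vector whose
$E^u$- or $E^s$-component has length at least $2c$.

Extend the splitting continuously, and call $v\ne0$ \textit{steep} if its
$E^u$-component has length at least $c|v|$. The cone criterion for dominated
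splittings \cite[Appendix B]{BDV} gives a compact neighborhood $U$ of $K_Q$ and
$C,\nu>0$ with the following properties. If $q,\dots,\Phi^kq\in U$, $v$ is a
steep unit vector at $q$, and $J_l=|d\Phi^l(q)v|$, then
\begin{align}
\lVert d\Phi^{k-l}(\Phi^lq)\rVert\le CJ_k/J_l,\qquad
J_k/J_l\ge C^{-1}e^{\nu(k-l)},\qquad0\le l\le k.\label{cone}
\end{align}
Moreover, the direction of $d\Phi^k(q)v$ tends to $E^u(q')$ when $k\to\infty$
and $\Phi^kq\to q'\in K_Q$. We choose $\nu$ so that the same holds for
$\Phi^{-1}$ and $E^s$, and we use this $\nu$ in (\ref{cost}).

Suppose there are Lagrangian discs with centers $q_j\in Q$ and radii
$\ell_j\to0$ on which $D_++D_-=o(\ell_j)$. Along a subsequence $q_j$ converges
to a point of $K_Q$. Reversing time if necessary, we may assume that the discs
contain curves $\exp_{q_j}(\tau\ell_jv_j)$, $|\tau|\le1$, $|v_j|=1$, all of
whose tangent vectors are steep. Fix a neighborhood $U'\Subset U^\circ$ of
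$K_Q$ and a small $\varepsilon>0$. With $J_l=|d\Phi^l(q_j)v_j|$, let $k_j$ be
the largest integer such that
\begin{align*}
\Phi^lq_j\in U',\qquad\ell_jJ_l\le\varepsilon\qquad\mbox{for }0\le l\le k_j.
\end{align*}
Then $k_j\to\infty$, and $\sum_{l\le k_j}\ell_jJ_l\le C\varepsilon$ by
(\ref{cone}).

For each $\tau$ we consider two sequences issuing from
$\exp_{q_j}(\tau\ell_jv_j)$: its true orbit, and a sequence in $Q$ of cost
$o(\ell_j)$ in (\ref{cost}). In exponential coordinates at $\Phi^kq_j$ either
of them satisfies
\begin{align*}
y_0=\tau\ell_jv_j+e_0,\qquad y_k=d\Phi\,y_{k-1}+N_k(y_{k-1})+e_k,
\end{align*}
where $N_k(0)=0$ and $|N_k(y)-N_k(y')|\le C(|y|+|y'|)|y-y'|$. The kicks $e_k$
vanish for the true orbit, and otherwise $\sum_k|e_k|/J_k=o(\ell_j)$. Duhamel's
formula and (\ref{cone}) give, by induction on $k\le k_j$,
\begin{align}
|y_k-\tau\ell_jd\Phi^kv_j|
\le CJ_k\Bigl(\sum_{l<k}\frac{|y_l|^2}{J_l}+o(\ell_j)\Bigr)
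\le\frac12\ell_jJ_k,\label{lin}
\end{align}
provided $\varepsilon$ is small and $j$ is large. For two such sequences the
same argument gives
\begin{align}
|y_k-y_k'|\le CJ_k(\ell_j|\tau-\tau'|+o(\ell_j)),\label{diff}
\end{align}
and the term $o(\ell_j)$ is absent if both are true orbits.

By (\ref{diff}) the curves
$\Gamma_j(\tau)=\Phi^{k_j}\exp_{q_j}(\tau\ell_jv_j)$ are uniformly Lipschitz,
so along a subsequence they converge to a curve $\Gamma$. Using (\ref{diff})
again, together with the tail of the sequence in $Q$, we get
\begin{align*}
D_+(\Gamma_j(\tau))\le(CJ_{k_j}+e^{\nu k_j})\,o(\ell_j)\to0.
\end{align*}
Hence $\Gamma\subset\T_+\cap Q$. By (\ref{lin}) the true orbits stay in $U$ up
to time $k_j\to\infty$, so $\Gamma\subset\T_-$ as well. In particular
$\Phi^{k_j+1}q_j\to\Phi\Gamma(0)\in K_Q$, and the maximality of $k_j$ forces
$\ell_jJ_{k_j+1}>\varepsilon$. Now (\ref{lin}) shows that $\Gamma$ is not
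constant. The bounded vectors $\Gamma_j'(\tau)$ approach $E^u(\Gamma(\tau))$,
so $\Gamma$ is tangent to $E^u$ almost everywhere. Finally $p$ is constant on
$\Gamma$, and a dilation moves $\Gamma$ into $K_1$. This contradicts (A).
\hfill$\square$

\medskip
\noindent
\textit{Proof of Theorem \ref{classes} under} (B).
It is enough to prove $d(\cdot,K)\le C(D_++D_-)$ for some $\nu>0$. Over $K_Q$
we have $T(T^*M)=E^s\oplus E^0\oplus E^u$, where $E^0$ is spanned by $H_p$ and
$\xi\cdot\partial_\xi$, and $E^s$, $E^u$ are contracted at a rate $\kappa>0$ in
the future and in the past, respectively. We first show that there are an
integer $N$ and an open neighborhood $U$ of $K_Q$ such that
\begin{align}
3\,d(q,K)\le d(\Phi^Nq,K)+d(\Phi^{-N}q,K),\qquad q\in U.\label{three}
\end{align}
Call the right-hand side $\eta$, and choose $q^\pm\in K$ with
$d(\Phi^{\pm N}q,\Phi^{\pm N}q^\pm)\le\eta$. Keep $N$ fixed and let $q$ approach
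$K_Q$. Then $\eta\to0$ and $d(q,q^\pm)=O(\eta)$. In coordinates adapted to the
splitting at $q^+$, linearization shows that the $E^u$-component of $q-q^+$ and
the $E^s$-component of $q-q^-$ are at most $Ce^{-\kappa N}\eta+o(\eta)$, with
$C$ independent of $N$. Dilate $q^\pm$ to the energy level of $q$. The local
weak stable manifold of $q^+$ and the local weak unstable manifold of $q^-$
meet along a trajectory, which lies in $K$. Up to errors $o(\eta)$, one of its
points has the $E^u$-coordinate of $q^+$, the $E^s$-coordinate of $q^-$ and the
$E^0$-coordinate of $q$. Thus $d(q,K)\le Ce^{-\kappa N}\eta+o(\eta)$, and
(\ref{three}) follows for large $N$.

Define $\nu$ by $e^{-\nu N}=1/2$. Since $D_\pm\ge d(\cdot,Q)$ and $D_\pm$ is
Lipschitz, we may assume $q\in Q$. Joining minimizing sequences for $D_+(q)$
and $D_-(q)$, we obtain $q_k\in Q$, $k\in\Z$, with $q_0=q$ and
\begin{align*}
\sum_{k\in\Z}e^{-\nu|k|}e_k\le C(D_+(q)+D_-(q)),\qquad
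e_k=d(\Phi q_{k-1},q_k).
\end{align*}
Put $d_m=d(q_{mN},K)$. For a sufficiently large $N_1\ge N$,
\begin{align*}
3d_m\le d_{m-1}+d_{m+1}+C\sum_{|k-mN|\le N_1}e_k.
\end{align*}
If $q_{mN}\in U$, this follows from (\ref{three}). Otherwise the last sum is
bounded below, because the trajectories from the compact set $Q\setminus U$
leave a neighborhood of $Q$ within a bounded time in one direction. Multiply by
$2^{-|m|}$ and sum over $m$. Since $2+1/2<3$, we obtain
$d_0\le C(D_+(q)+D_-(q))$.
\hfill$\square$

\smallskip
\noindent
{\bf Remark}\
Hyperbolicity entered only through (\ref{three}). If $K$ is a normally
hyperbolic symplectic submanifold as in \cite{WZ,NZ2}, then (\ref{three})
follows by linearization. The condition on discs holds as well, since a proper
symplectic subspace contains no Lagrangian subspace of the ambient space.

\section{Uncertainty estimates}

In this section there is no semiclassical parameter, and $a^\w=a^\w(x,D_x)$
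acts on $L^2(\R^n)$. A Lagrangian disc is now a ball in an affine Lagrangian
subspace of $\R^{2n}$. Suppose a bounded Borel function $a$ is constant along a
Lagrangian subspace $L$. Choose a linear symplectic map $O$ taking $\{x=0\}$ to
$L$, and let $\mu(O)$ be an associated metaplectic operator. Then $a\circ O$
depends on $x$ only, and $\mu(O)^{-1}a^\w\mu(O)$ is the multiplication by
$a\circ O$. In particular, on such functions the Weyl quantization preserves
inequalities.

\begin{proposition}\label{up}
For $\delta>0$ there is $c_0=c_0(n,\delta)\in(0,1]$ with the following
property. Let $f_\pm\colon\R^{2n}\to[0,\infty)$ be $1$-Lipschitz and constant
along Lagrangian subspaces $L_\pm$. Suppose that
\begin{align}
\max_\Delta\,(f_++f_-)\ge\delta\ell\label{por}
\end{align}
for every Lagrangian disc $\Delta$ of every radius $\ell>0$. Then
\begin{align*}
\min(1,f_+)^\w+\min(1,f_-)^\w\ge c_0.
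\end{align*}
\end{proposition}

This plays the role that the fractal uncertainty principles of \cite{BD,Co}
play in earlier work. The subspaces $L_\pm$ need not be transversal. We prepare
two lemmas, in which $w\in{\mathcal S}'(\R^k)$ is nonzero, $X=\supp w$ and
$\Xi=\supp\hat w$. The first is a gap theorem of the type due to Beurling and
Shapiro \cite{Sh}. Its proof follows the argument with the Hopf lemma that is
used for the microlocal Holmgren and watermelon theorems \cite{Sj,Ho}.

\begin{lemma}\label{normal}
Let $y\in\R^k$, and let $x_0$ be a point of $X$ nearest to $y$. Then
$\dist(t(y-x_0),\Xi)=o(t)$ as $t\to+\infty$.
\end{lemma}
\textit{Proof.}
We may assume $y\ne x_0=0$. Put $e=y/|y|$ and $a=\min(1,|y|)$, so that
$\dist(\sigma e,X)=\sigma$ for $0\le\sigma\le a$. If the assertion fails, there
are $t_j\to\infty$ and $\eta\in(0,1)$ with $\dist(e,\Xi/t_j)\ge2\eta$. Consider
the entire functions
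\begin{align*}
w_j(z)=\int w(x)e^{-t_j(z-x)^2/2}dx
=(2\pi t_j)^{-k/2}\int\hat w(\xi)e^{iz\cdot\xi-|\xi|^2/(2t_j)}d\xi.
\end{align*}
We may insert cutoffs to arbitrarily small fixed neighborhoods of $X$ and
$\Xi$. Since $w$ is tempered, this gives
\begin{align*}
\frac{\log|w_j(z)|}{t_j}\le\frac{|\im z|^2}2
-\frac12\max\{\dist(\re z,X),\dist(-\im z,\Xi/t_j)\}^2+o(1),
\end{align*}
locally uniformly in $z\in\C^k$. For $x\in\R^k$, $|x|\le1$, the function
\begin{align*}
U(\zeta)=t_j^{-1}\log|w_j(x+\zeta e)|+\re\zeta^2/2,\qquad\zeta=\sigma+i\tau,
\end{align*}
is subharmonic, and $U\le\sigma^2/2+o(1)$ on bounded sets. On the rectangle
$\Pi=[0,a]+i[-2,2]$ we have $U\le|x|+o(1)$. On its boundary segment
$\{\sigma=0,\ |\tau+1|\le\eta\}$ we have $U\le-\eta^2/2+o(1)$. By the Hopf
lemma, the harmonic measure of this segment in $\Pi$ is at least a positive
multiple of $\sigma$ near $\zeta=0$. Hence $U\le|x|-c\sigma+o(1)$ near $0$ in
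$\Pi$, with $c>0$ independent of $j$ and $x$. The mean value inequality on a
small circle $|\zeta|=\varrho$ yields
\begin{align*}
U(0)\le|x|+\varrho^2/2-c\varrho/\pi+o(1).
\end{align*}
Fixing $\varrho$ small, we see that $w_j$ is exponentially small in $t_j$ on a
real neighborhood of $0$. But $(t_j/2\pi)^{k/2}w_j\to w$ on $\R^k$, and so
$0\notin X$, a contradiction.
\hfill$\square$

\begin{lemma}\label{discs}
For each $\eta>0$ there are Lagrangian discs in $\R^{2k}$, of arbitrarily large
radius $\ell$, which lie within distance $\eta\ell$ of $X\times\Xi$.
\end{lemma}
\textit{Proof.}
Choose $t_j\to\infty$ so that $\dist(\cdot,X/t_j)$ converges locally uniformly.
The limit is the distance to a closed set $X_\infty\ni0$. Let $\Xi_\infty$ be
the closed cone of all $\xi$ such that $\dist(t\xi,\Xi)=o(t)$ as
$t\to+\infty$. Then $\dist(\cdot,\Xi/t_j)\to0$ locally uniformly on
$\Xi_\infty$. For $y\in\R^k$ take $x_j\in X$ nearest to $t_jy$, and let
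$\pi(y)$ be a limit point of $x_j/t_j$. It is a point of $X_\infty$ nearest to
$y$, and $y-\pi(y)\in\Xi_\infty$ by Lemma~\ref{normal}.

The point $\pi(y)$ is a subgradient at $y$ of the finite convex function
$\sup_{x\in X_\infty}(x\cdot y-|x|^2/2)$. By Alexandrov's theorem, the
subdifferential of such a function is differentiable almost everywhere, with
symmetric derivative \cite[Theorem 13.51]{RW}. So there are $y_0$ and a
symmetric matrix $B$ such that $\pi(y_0+v)=\pi(y_0)+Bv+o(|v|)$. The subspace
\begin{align*}
L=\{(Bv,v-Bv);\ v\in\R^k\}
\end{align*}
is Lagrangian. The disc parallel to $L$ with center $(\pi(y_0),y_0-\pi(y_0))$
and radius $\varrho$ lies within $o(\varrho)$ of $X_\infty\times\Xi_\infty$ as
$\varrho\to0$. Fix $\varrho$ so that this error is at most $\eta\varrho/2$, and
dilate the disc by $t_j$.
\hfill$\square$

\medskip
\noindent
\textit{Proof of Proposition \ref{up}.}
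Suppose the assertion is false. Then there are $\varepsilon_j\to0$, admissible
pairs $f_{\pm,j}$, and unit vectors $v_j$ on which the quadratic form in
question is at most $\varepsilon_j^3$. The vectors
\begin{align*}
v_{\pm,j}=(1_{\{f_{\pm,j}>\varepsilon_j\}})^\w v_j
\end{align*}
satisfy $\lVert v_{\pm,j}\rVert\le\varepsilon_j$. Let $\varphi$ be a normalized
Gaussian, let $\tau_Y$ be the phase space translation by $Y\in\R^{2n}$, and put
$Tv(Y)=(v,\tau_Y\varphi)$. Recall that $(2\pi)^{-n/2}T$ is an isometry. The
function
\begin{align*}
\Theta_j=\langle\cdot\rangle^{-2n-1}*\bigl(|Tv_j|^2
+\varepsilon_j^{-2}|Tv_{+,j}|^2+\varepsilon_j^{-2}|Tv_{-,j}|^2\bigr)
\end{align*}
is positive, and $\int\Theta_j\le C\int|Tv_j|^2$. Hence
$\Theta_j(Y_j)\le C|Tv_j(Y_j)|^2$ at some point $Y_j$. The hypotheses are
invariant under translations, so we may assume $Y_j=0$. Divide $v_j$ and
$v_{\pm,j}$ by $Tv_j(0)$. In the norm
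$\lVert\langle Y\rangle^{-n-1/2}Tv\rVert_{L^2}$ the sequence $v_j$ is now
bounded, and $v_{\pm,j}\to0$. Along a subsequence, $v_j\to w$ and
$v_{\pm,j}\to0$ in ${\mathcal S}'$. We have $w\ne0$, since $(w,\varphi)=1$.

Choose orthogonal symplectic maps $O_{\pm,j}$ taking $\{x=0\}$ to $L_{\pm,j}$.
We may assume that $O_{\pm,j}\to O_\pm$, that $\mu(O_{\pm,j})\to\mu(O_\pm)$ on
${\mathcal S}$, and that $f_{\pm,j}\to f_\pm$ locally uniformly, where for the
moment $f_\pm\equiv\infty$ is allowed. If $\psi\in C_0^\infty(\R^n)$ is
supported where $f_\pm\circ O_\pm>0$, then for large $j$
\begin{align*}
(v_j,\mu(O_{\pm,j})\psi)=(v_{\pm,j},\mu(O_{\pm,j})\psi)\to0.
\end{align*}
Therefore
\begin{align}
f_\pm\circ O_\pm=0\quad\mbox{on }\supp\mu(O_\pm)^{-1}w.\label{vanish}
\end{align}
In particular $f_\pm$ are finite. They satisfy (\ref{por}) and are constant
along $L_\pm=\lim L_{\pm,j}$. Property (\ref{vanish}) persists if $O_\pm$ is
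replaced by another symplectic map taking $\{x=0\}$ to $L_\pm$, because the
metaplectic operators then differ by a linear change of variables and a
quadratic phase factor.

Any pair of Lagrangian subspaces can be brought to the form
\begin{align*}
L_+=\{x=0\},\qquad L_-=\{\xi'=0,\ x''=0\},\qquad
x=(x',x'')\in\R^k\times\R^{n-k},
\end{align*}
by a linear symplectic map. This changes only $\delta$ and the Lipschitz
constants. Now $f_+=f_+(x',x'')$ vanishes on $\supp w$, and $f_-=f_-(\xi',x'')$
vanishes on the support of the partial Fourier transform of $w$ in $x'$. If
$k=0$, then $f_++f_-$ is constant on $L_+$, contrary to (\ref{por}). If $k>0$,
pair $w$ in the variable $x''$ with a compactly supported test function so as
to obtain a nonzero $w'\in{\mathcal S}'(\R^k)$. By the Lipschitz bounds,
$f_+(\cdot,0)$ is bounded on $\supp w'$, and $f_-(\cdot,0)$ is bounded on
$\supp\widehat{w'}$. Let $\Delta'$ be a disc of radius $\ell$ given by
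Lemma~\ref{discs} for $w'$. Then
\begin{align*}
f_++f_-\le C+C\eta\ell\quad\mbox{on }
\Delta'\times\{x''=0,\ |\xi''|\le\ell\}.
\end{align*}
This set contains a Lagrangian disc of radius $\ell$. For small $\eta$ and
large $\ell$ we contradict (\ref{por}).
\hfill$\square$

\section{Commutator estimates}

From now on $g$ is Lagrangian nontrapping, and $P=h^2H$. Let $S_{1/2}$ be the
class of $h$-dependent functions on $T^*M$ with
$|\partial^\beta a|\le C_\beta h^{-|\beta|/2}$ on compact sets. Fix a locally
finite partition of unity $\chi_j\ge0$ on $M$ subordinate to coordinate balls,
and real cutoffs $\psi_j$ supported in these balls with $\psi_j=1$ near
$\supp\chi_j$. For $a\in S_{1/2}$ supported in a fixed compact set we put
\begin{align*}
\op(a)=\sum_j\op_j(\chi_ja),\qquad
\op_j(a)=g^{-\frac14}\psi_ja^\w(x,hD_x)\psi_jg^{\frac14},
\end{align*}
where $g=\det(g_{kl})$. These operators are uniformly bounded, and self-adjoint
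for real $a$. If $a'\in C_0^\infty(T^*M)$ is independent of $h$ and equals $1$
on a fixed neighborhood of $\supp a$, then
\begin{align}
\op(a)=\op(a')\op(a)\op(a')+O(h^\infty).\label{local}
\end{align}
We refer to \cite[Chapter 4]{Zw1} for the calculus on $\R^n$.

\begin{lemma}\label{calc}
If $a$ and $H_pa$ belong to $S_{1/2}$ and are supported in a fixed compact set,
then $\frac ih[P,\op(a)]=\op(H_pa)+O(h^{1/2})$.
\end{lemma}
\textit{Proof.}
In a chart, $g^{1/4}Pg^{-1/4}=p^\w+h^2V_0(x)$ with $V_0$ smooth. The terms of
second order cancel in a Weyl commutator, and so
\begin{align*}
\tfrac ih[P,\op_j(\chi_ja)]
=\op_j(\chi_jH_pa+aH_p\chi_j)+O(h^2h^{-3/2}).
\end{align*}
Since $\sum_jH_p\chi_j=0$, it remains to check that $\op_j$ and $\op_k$ agree
modulo $O(h^{1/2})$ on symbols in $S_{1/2}$ supported where $\psi_j=\psi_k=1$.
Change coordinates in the kernel and expand about the midpoint $(x+y)/2$. The
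terms linear in $x-y$ vanish by symmetry. Thus the new amplitude differs from
the transformed symbol by
$h^{-1/2}\sum_{|\beta|=2}(x-y)^\beta a_\beta(x,y,\xi)$, with $a_\beta$ of class
$S_{1/2}$. Integration by parts replaces $(x-y)^\beta$ by $(hD_\xi)^\beta$,
which gains a factor $h$. The Calder\'on--Vaillancourt theorem completes the
proof.
\hfill$\square$

\smallskip
We now define the escape function. Let $c_0$ be given by
Proposition~\ref{up}, and put $\varepsilon=\nu c_0/16$. Take a radial function
$\chi\in C_0^\infty(\R^{2n})$, $\chi\ge0$, supported in the unit ball and of
integral $1$, and set
\begin{gather*}
G_\pm(q)=\int_{T_q(T^*M)}
\log\bigl(1+h^{-1/2}D_\pm(\exp_q(\varepsilon h^{1/2}v))\bigr)\chi(v)\,dv,\\
G=\int_0^1(G_+\circ\Phi_t-G_-\circ\Phi_{-t})\,dt.
\end{gather*}
The function $\log(1+h^{-1/2}D_\pm)$ has Lipschitz constant $h^{-1/2}$. Hence
it differs from $G_\pm$ by at most $\varepsilon$, and for small $h$ we have on
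compact sets
\begin{align}
\begin{split}
&|G|\le\log(1/h),\qquad
|\partial^\beta G|\le C_\beta h^{-|\beta|/2}\quad(\beta\ne0),\\
&|G(q)-G(q')|\le C\log(2+h^{-1/2}d(q,q')).
\end{split}\label{G}
\end{align}
The same derivative bounds hold for $G_\pm$. By (\ref{mono}), the function
\begin{align*}
b=H_pG=(G_+\circ\Phi-G_+)+(G_-\circ\Phi^{-1}-G_-)
\end{align*}
is bounded on $Q$, and so it is of class $S_{1/2}$ there. Put
$c_1=\min(1,\nu c_0/8)$.

\begin{lemma}\label{limit}
Suppose that $h_j\to0$, $q_j\to q_*\in Q^\circ$, and that
$b(q_j+h_j^{1/2}Y;h_j)\to b_\infty(Y)$ locally uniformly. Then
$b_\infty^\w(x,D_x)\ge2c_1$.
\end{lemma}
\textit{Proof.}
We identify $T_{q_*}(T^*M)$ with $\R^{2n}$ by an orthonormal symplectic basis.
Passing to a subsequence, we write $b_\infty=b_++b_-$, where $b_\pm$ is the
limit of $G_\pm\circ\Phi^{\pm1}-G_\pm$, and we assume that each of the
sequences $h_j^{-1/2}D_\pm(q_j)$ is bounded or tends to infinity.

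Suppose $h_j^{-1/2}D_+(q_j)$ is bounded. Take $f_0,f_1$ from Lemma~\ref{blow}
with $\ell_j=h_j^{1/2}$, and put $f_+=f_0$. With
$\chi_\varepsilon=\varepsilon^{-2n}\chi(\cdot/\varepsilon)$ we have
\begin{align*}
b_+=(\chi_\varepsilon*\log(1+f_1))\circ d\Phi-\chi_\varepsilon*\log(1+f_0).
\end{align*}
So $b_+$ and $f_+$ are constant along the same Lagrangian subspace. By
(\ref{mono}) and the concavity of the logarithm,
\begin{align*}
b_+\ge\log\frac{1+e^\nu f_+}{1+f_+}-2\varepsilon
\ge\frac\nu2\min(1,f_+)-2\varepsilon,
\end{align*}
and this inequality passes to the Weyl quantizations.

Suppose instead that $h_j^{-1/2}D_+(q_j)\to\infty$. Then the oscillation of
$\log(1+h_j^{-1/2}D_+)$ on balls of radius $O(h_j^{1/2})$ about $q_j$ and
$\Phi q_j$ tends to zero. By (\ref{mono}), $b_+$ is a constant not less than
$\nu$.

The same alternative holds for $b_-$. If the second case occurs for either
sign, then $b_\infty^\w\ge\nu-2\varepsilon\ge2c_1$. Otherwise we apply
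Definition~\ref{def} to discs with center $q_j+h_j^{1/2}Y$ and radius
$h_j^{1/2}\ell$, and find in the limit that $f_\pm$ satisfy (\ref{por}).
Proposition~\ref{up} gives $b_\infty^\w\ge\nu c_0/2-4\varepsilon\ge2c_1$.
\hfill$\square$

\smallskip
To return from the limits to small $h$ we use a lemma in the spirit of the
method of limit operators; compare \cite{LS}.

\begin{lemma}\label{garding}
Let $\sigma_j$ be real symbols on $\R^{2n}$, bounded in $S(1)$. Suppose that
$\sigma_\infty^\w\ge c$ whenever $\sigma_\infty$ is a locally uniform limit of
translates of a subsequence of $\sigma_j$. Then $\sigma_j^\w\ge c-o(1)$ as
$j\to\infty$.
\end{lemma}
\textit{Proof.}
Suppose that $(\sigma_j^\w v_j,v_j)\le c'<c$ for unit vectors $v_j$, along a
subsequence. Take a real $\phi\in C_0^\infty(\R^n)$ with $\lVert\phi\rVert=1$,
and for large $\varrho$ put
\begin{align*}
\phi_y(x)=\varrho^{-n/2}\phi((x-y)/\varrho),\qquad
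v_{y\eta}=\phi_\eta(D_x)\phi_y(x)v_j.
\end{align*}
The symbol of $\int\phi_y\sigma^\w\phi_y\,dy$ is the convolution of $\sigma$ in
$\xi$ with the probability density
$(2\pi)^{-n}\varrho^n|\hat\phi(\varrho\xi)|^2$. It differs from $\sigma$ by
$O(\varrho^{-1})$ in $S(1)$. The same is true with $x$ and $\xi$ exchanged.
Hence $\iint\lVert v_{y\eta}\rVert^2dyd\eta=1$ and
\begin{gather*}
\iint(\sigma_j^\w v_{y\eta},v_{y\eta})\,dyd\eta\le c'+C\varrho^{-1},\\
\iint\bigl(\lVert(x-y)v_{y\eta}\rVert^2
+\lVert(D_x-\eta)v_{y\eta}\rVert^2\bigr)dyd\eta\le C\varrho^2.
\end{gather*}
Add $\varrho^{-3}$ times the second inequality to the first. We find
$Y_j=(y_j,\eta_j)$ such that the normalized translate $w_j$ of $v_{y_j\eta_j}$
satisfies
\begin{align*}
(\sigma_j(\cdot+Y_j)^\w w_j,w_j)
+\varrho^{-3}(\lVert xw_j\rVert^2+\lVert D_xw_j\rVert^2)
\le c'+C'\varrho^{-1}.
\end{align*}
Fix $\varrho$ so that the right-hand side is less than $c$. The sequence $w_j$
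is then precompact in $L^2$. Along a subsequence $w_j\to w$ in norm and
$\sigma_j(\cdot+Y_j)\to\sigma_\infty$ locally uniformly, so the operators
converge weakly. Thus $(\sigma_\infty^\w w,w)<c$ with $\lVert w\rVert=1$, a
contradiction.
\hfill$\square$

\smallskip
In what follows $s\in(0,1]$ is a parameter which may depend on $h$, and
$\lambda=h^{-2s}$. By (\ref{G}), $\lambda^{-1}e^{\pm2sG}$ is bounded in
$S_{1/2}$. All constants are independent of $s$ and $h$.

\begin{lemma}\label{weight}
Let $\alpha\in C_0^\infty(Q^\circ)$, $\alpha\ge0$, and let $\sigma=1$ or
$\sigma=b-c_1$. For sufficiently small $s$ and $h$,
\begin{align*}
\op(\alpha e^{-2sG}\sigma)\ge c\lambda^{-1}\op(\alpha)-C\lambda h^{1/2},
\qquad c>0.
\end{align*}
\end{lemma}
\textit{Proof.}
Replacing $\alpha$ by $\chi_j\alpha$, we may work in one chart. We modify the
symbols away from $\supp\alpha$ so that they are defined on $\R^{2n}$. We
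replace $\sigma$ by $\psi\sigma+1-\psi$, where $0\le\psi\le1$ is a cutoff in
$Q^\circ$ and in the chart, equal to $1$ near $\supp\alpha$. We compose $G$
with a smooth map into the chart which is the identity near $\supp\alpha$ and
constant outside a compact set. Then (\ref{G}) holds globally. Finally we
rescale phase space by $h^{1/2}$, which turns $S_{1/2}$ into $S(1)$ and
$a^\w(x,hD_x)$ into $a^\w(x,D_x)$. Lemmas~\ref{limit} and \ref{garding} give
$\sigma^\w\ge c_1/2$ for small $h$.

By (\ref{G}), $m=e^{-sG}$ is an order function with uniform constants, and
$\nabla m^{\pm1}=O(s)$ in $S(m^{\pm1})$. The remainder $a_1\#a_2-a_1a_2$ of the
Weyl product is estimated bilinearly by $\nabla a_1$ and $\nabla a_2$. Hence,
in $S(1)$,
\begin{align*}
m^{-1}\#(m^2\sigma)\#m^{-1}=\sigma+O(s),\qquad m^{\pm1}\#m^{\mp1}=1+O(s).
\end{align*}
For small $s$ the operator $(m^{-1})^\w$ is therefore invertible, and
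$(m^{-1})^\w(m^2\sigma)^\w(m^{-1})^\w\ge c_1/4$. Since
$\lVert(m^{-1})^\w\rVert^2\le C\lambda$, we obtain
\begin{align}
(m^2\sigma)^\w\ge c\lambda^{-1}.\label{pos}
\end{align}

Put $a=(\alpha+h)^{1/2}$. Before rescaling, $|\nabla\alpha|\le C\alpha^{1/2}$
implies $|\partial^\beta a|\le C_\beta h^{(1-|\beta|)/2}$ for $\beta\ne0$.
After rescaling, this says that $\nabla a=O(h^{1/2})$ in $S(1)$. Thus
\begin{align*}
a\#(m^2\sigma)\#a=\alpha m^2\sigma+O(\lambda h^{1/2}),\qquad
a\#a=\alpha+O(h^{1/2}).
\end{align*}
It remains to multiply (\ref{pos}) by $a^\w$ on both sides.
\hfill$\square$

\begin{proposition}\label{mourre}
Let $\alpha\in C_0^\infty(Q^\circ)$, $\alpha\ge0$, and let
$a,a',a''\in C_0^\infty(T^*M\setminus0)$ be real. Assume that $a^2\le\alpha$,
that $a'=1$ near $\supp\alpha$, and that $a''=1$ near the closure of
$\{H_p\alpha>0\}$. Denote their quantizations by $A,A',A''$, and put
$F=\op(\alpha e^{-2sG})$. There is $s_0>0$ such that, for $0<s\le s_0$ and
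small $h$,
\begin{gather}
\tfrac ih[P,F]\le-2c_1sF+C\lambda\bigl((A'')^2+h^{1/2}(A')^2\bigr)
+O(h^\infty),\label{M1}\\
A^2\le C\lambda F+C\lambda^2h^{1/2}(A')^2+O(h^\infty).\label{M2}
\end{gather}
\end{proposition}
\textit{Proof.}
Choose $\psi\in C_0^\infty(T^*M;[0,1])$ such that $\psi=1$ on
$\{H_p\alpha>0\}$ and $a''=1$ near $\supp\psi$. Then
$\alpha_1=-(1-\psi)H_p\alpha\ge0$. Put
\begin{align*}
B=\tfrac ih[P,F]+2c_1sF-\op(\psi e^{-2sG}H_p\alpha).
\end{align*}
By Lemmas~\ref{calc} and \ref{weight} and the sharp G\r{a}rding inequality for
$\alpha$ and $\alpha_1$,
\begin{align*}
B=-\op(\alpha_1e^{-2sG})-2s\op(\alpha e^{-2sG}(b-c_1))+O(\lambda h^{1/2})
\le C\lambda h^{1/2}.
\end{align*}
As in (\ref{local}), $B=A'BA'+O(h^\infty)$, so that
$B\le C\lambda h^{1/2}(A')^2+O(h^\infty)$. In the same way
$\op(\psi e^{-2sG}H_p\alpha)\le C\lambda(A'')^2+O(h^\infty)$. This proves
(\ref{M1}). Next, $A^2\le\op(\alpha)+Ch\le C\lambda F+C\lambda^2h^{1/2}$ by the
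sharp G\r{a}rding inequality and Lemma~\ref{weight}. Multiplying by $A'$ on
both sides gives (\ref{M2}).
\hfill$\square$

\section{Proof of the main theorems}

Let $\alpha_0=\phi_1(r)\phi_2(p)$, where $\phi_1$ is smooth and nonincreasing,
equals $1$ for $r\le R_0$ and vanishes near $[R,\infty)$, and
$\phi_2\in C_0^\infty((1/2,2);[0,1])$ equals $1$ on $[2/3,3/2]$. By
(\ref{convex}),
\begin{align}
\overline{\{H_p\alpha_0>0\}}\subset Q\cap\{r\ge R_0,\ H_pr\le0\}
\subset Q\setminus\T_-.\label{in}
\end{align}

\noindent
\textit{Proof of Theorem \ref{main}.}
Here $V=0$. We apply Proposition~\ref{mourre} with $\alpha=\alpha_0$. We take
$a=1$ near $K\cap\{3/4\le p\le5/4\}$ and, using (\ref{in}), we take $\supp a''$
disjoint from $\T_-$. Let $v$ be in the domain of $P$, and put $f=(P-iW-z)v$.

Every backward trajectory from $\supp a''$ enters $\{W>0\}$. Every backward
trajectory in $\{p=\re z\}$ enters $\{W>0\}$ or the interior of $\{a=1\}$.
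Moreover $(Wv,v)\le\lVert f\rVert\lVert v\rVert+\gamma h\lVert v\rVert^2$,
which controls $v$ near infinity. The elliptic estimate and propagation of
singularities \cite[Appendix E]{DZw} therefore give, for small $h$,
\begin{align}
\lVert A''v\rVert\le Ch^{-1}\lVert f\rVert+O(h^\infty)\lVert v\rVert,\qquad
\lVert v\rVert\le C\lVert Av\rVert+Ch^{-1}\lVert f\rVert.\label{prop}
\end{align}
Since $FW=O(h^\infty)$ and $\lVert F\rVert\le C\lambda$, we also have
\begin{align*}
(\tfrac ih[P,F]v,v)=\frac{2\im z}h(Fv,v)
+O(\lambda h^{-1})\lVert f\rVert\lVert v\rVert+O(h^\infty)\lVert v\rVert^2.
\end{align*}
We choose
\begin{align*}
\gamma=c_1\min(s_0/2,1/16),\qquad s=\frac1{\log(1/h)}+\frac{|\im z|}{c_1h}.
\end{align*}
Then $s\le s_0$ for small $h$, $2c_1s+2\im z/h=2c_1/\log(1/h)$, and
$\lambda^2=e^4h^{-4|\im z|/(c_1h)}\le e^4h^{-1/4}$. Combining (\ref{M1}),
(\ref{M2}) and (\ref{prop}), we obtain
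\begin{align*}
\lVert v\rVert^2\le C\lambda^2\log(1/h)
\bigl(h^{-1}\lVert f\rVert\lVert v\rVert+h^{-2}\lVert f\rVert^2
+h^{1/2}\lVert v\rVert^2\bigr).
\end{align*}
The last term is absorbed on the left, and so
$\lVert v\rVert\le C\lambda^2h^{-1}\log(1/h)\lVert f\rVert$. The adjoint of
$P-iW-z$ is its complex conjugate and obeys the same estimate. Hence $P-iW-z$
is invertible, with the stated bound.
\hfill$\square$

\medskip
\noindent
\textit{Proof of Theorem \ref{sing}.}
Let $I$ be an open interval and $\beta\in[0,\infty]$. We say that
$u=O(h^\beta)$ near $q$ if $\lVert\op(a)u(t)\rVert=O(h^\beta)$ locally
uniformly in $t\in I$, for some $a\in C_0^\infty(T^*M\setminus0)$ with
$a(q)\ne0$. This property is invariant under dilations of the fibers. It is
also invariant under $\Phi_\tau$, by Egorov's theorem for $e^{-ih\tau H}$ with
$\tau$ fixed; compare \cite[Lemma 3.5]{IN}. Let $S$ be the set of points near
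which $u$ is not $O(h^\infty)$. Both $S$ and $\wf_{t_0}(u)$ are closed, conic
and invariant under the flow. A trajectory in $\T_+$ accumulates on
$K\subset\T_-$, which proves the implication $\Leftarrow$ in (\ref{iff}).

Conversely, suppose that $\wf_{t_0}(u)$ does not meet $\T_+\setminus\T_-$. Up
to dilation, every trajectory in $\T_+\setminus\T_-$ passes through the compact
set $\T_+\cap\{r=R,\ p=1\}$. We can thus choose $I\ni t_0$ so that
$S\cap\T_+\subset K$.

We claim that $S\setminus\T_-$ is closed in $T^*M\setminus0$. Suppose that
$q_j\in S\setminus\T_-$ converges to $q\in\T_-$. Take $R'>R$ larger than the
supremum of $r$ on the backward trajectory of $q$, and let $\tau_j>0$ be the
first time at which $r(\Phi_{-\tau_j}q_j)=R'$. Then $\tau_j\to\infty$. A limit
point of $\Phi_{-\tau_j}q_j$ belongs to $S\cap\T_+\cap\{r=R'\}$, and this set
is empty. The claim follows.

We now prove by induction on $k$ that
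\begin{align}
u=O(h^{k/5})\quad\mbox{near every point of }\T_-.\label{ind}
\end{align}
This is trivial for $k=0$. Assume it for some $k$. By a partition of unity,
\begin{align}
\lVert\op(a')u(t)\rVert=O(h^{k/5})\quad\mbox{if }
\supp a'\cap(S\setminus\T_-)=\varnothing,\label{ind2}
\end{align}
locally uniformly in $I$, for $a'\in C_0^\infty(T^*M\setminus0)$. By the claim
there is a smooth function $\phi\ge0$ which equals $1$ near $\T_-\cap Q$ and
vanishes near $S\setminus\T_-$. Put $\alpha=\phi\alpha_0$. By (\ref{in}),
$H_p\alpha\le0$ in a neighborhood of $S$. In Proposition~\ref{mourre} we may
therefore take $a=1$ near $K_1$, $a'$ as in (\ref{ind2}), and $\supp a''$
disjoint from $S$. Let $s=1/\log(1/h)$, so that $\lambda=e^2$. By (\ref{M1}),
the function $y(t)=(Fu(t),u(t))$ satisfies
\begin{align*}
hy'(t)=(\tfrac ih[P,F]u(t),u(t))\le-2c_1sy(t)+Ch^{1/2+2k/5}
\end{align*}
on each compact subinterval of $I$. Integrating over $[t-\eta,t]$ with a small
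fixed $\eta>0$, we get
\begin{align*}
y(t)\le Ce^{-2c_1s\eta/h}+Ch^{1/2+2k/5}\log(1/h).
\end{align*}
Then (\ref{M2}) gives $\lVert Au(t)\rVert=O(h^{(k+1)/5})$, locally uniformly in
$I$. Every backward trajectory in $\T_-\cap\{p=1\}$ enters the interior of
$\{a=1\}$. Hence (\ref{ind}) holds for $k+1$.

Thus (\ref{ind2}) holds for all $k$. For $q\in\T_-$ the claim allows us to
choose $a'$ in (\ref{ind2}) with $a'(q)\ne0$. So $q\notin\wf_{t_0}(u)$, and
(\ref{iff}) is proved.

Finally, by \cite[Theorem 3.2]{IN}, a point $q\notin\T_-$ does not belong to
$\wf(u(t_0))$ if its scattering data satisfy
$(-2t_0\rho^-,\theta_-,\rho^-,\omega^-)\notin\wf^{\mathrm{rh}}(u_0)$. The proof
given there yields $q\notin\wf_{t_0}(u)$. Indeed, the hypothesis is open in
$t_0$, and one family $B(t,h)$ from \cite[Lemma 3.8]{IN}, constructed on a
slightly longer interval, serves for all times near $t_0$. Under the hypothesis
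of the second assertion, (\ref{iff}) therefore shows that
$\wf(u(t_0))\cap\T_-=\varnothing$, and (\ref{IN}) describes the rest. If
$r^Nu_0\in L^2(M)$ for all $N$, then $\wf^{\mathrm{rh}}(u_0)=\varnothing$, and
the same argument gives $\wf(u(t_0))=\varnothing$.
\hfill$\square$

\end{document}
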